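# Sampling and Counting Δ-Edge Colorings of Low Arboricity Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drawing a uniformly random edge coloring of a graph is a basic problem in sampling and approximate counting. A graph of maximum degree $\Delta$ can be edge colored with $\Delta+1$ colors, and a sparse graph of large degree with $\Delta$ colors. The published sampling algorithms, however, need about $2\Delta$ colors, even on planar graphs.

We close this gap for graphs of small arboricity $\alpha$. For every $q\ge\max\{\Delta,C\alpha\}$, where $C$ is an absolute constant, we draw an *exactly* uniform $q$-edge coloring in near-linear expected time, and we approximate the number of such colorings in near-quadratic time. We can also keep the coloring uniform under edge insertions and deletions, with polylogarithmic update time.

## 1 Introduction

Let $G=(V,E)$ be a simple graph with $n$ nodes, $m$ edges and maximum degree $\Delta$. A *$q$-edge coloring* gives every edge a color from $[q]$, so that edges with a common endpoint get different colors. No such coloring exists when $q<\Delta$, and one always exists when $q\ge\Delta+1$ [20]. We want to draw one of these colorings uniformly at random, and to estimate how many there are. Counting them exactly is #P-hard, even on planar multigraphs [6].

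**Sampling Edge Colorings.** The usual approach runs a Markov chain on the vertex colorings of the line graph, whose maximum degree can be $2\Delta-2$. Abdolazimi et al. [1] obtained a polynomial-time sampler in this way for $q\ge(10/3+\epsilon)\Delta$ and large $\Delta$. Wang et al. [22] lowered the bound to $(2+o(1))\Delta$, and very recently Haqi [15] reached $2\Delta+3$. Deterministic counting [8] and linear-time exact sampling [3] are known for larger palettes. The approach has essentially reached its limit, since the single-edge chain can be frozen when $q=2\Delta-1$ (see [10]).

Smaller palettes have been handled in special cases. On trees, the chain mixes in polynomial time with $\Delta+1$ colors [10, 7]. McKay and Wormald [19] sample the $\Delta$-edge colorings of $K_{k,\Delta}$ for $k=o(\Delta^{1/3})$. For planar graphs, we know of no published polynomial-time sampler that works with $1.99\Delta$ colors, although $\Delta$ colors suffice to color them when $\Delta$ is large. This leaves the following question.

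> Can we sample and approximately count the $q$-edge colorings of a sparse graph of large maximum degree in polynomial time, for every $q\ge\Delta$?

### 1.1 Our Contribution

We measure sparsity by the *arboricity* $\alpha$, the least integer such that every nonempty node set $S$ spans at most $\alpha(|S|-1)$ edges. Planar graphs have $\alpha\le3$, and every proper minor-closed family has $\alpha=O(1)$. By a theorem of Vizing [21], $\Delta$-edge colorings exist whenever $\Delta\ge4\alpha$. We show that the same condition, with a larger constant, lets us sample and count them.

**Theorem 1.** *Let $C=2^{35}$. Given a graph $G$ and an integer $q\ge\max\{\Delta,C\alpha\}$, we can:*

1. *output an exactly uniform $q$-edge coloring of $G$ in $O(n+m\log^2n)$ expected time, and*
2. *estimate the number of $q$-edge colorings of $G$ within a factor $1\pm\epsilon$, with probability at least $3/4$, in $\tilde O(n+m^2/\epsilon^2)$ expected time.*

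Here $\tilde O$ suppresses logarithmic factors. Theorem 1 answers the question for all graphs with $\Delta\ge C\alpha$, including all planar graphs with $\Delta\ge3C$. It assumes nothing about the girth, about how the nodes of large degree are joined to each other, or about how $\Delta$ compares with $n$. It also covers *every* graph with $\Delta+C\alpha$ colors, and so every planar graph with $\Delta+O(1)$ colors.

Our constant is very large and we have not optimized it, but the linear dependence on $\alpha$ is necessary. For each $\Delta\ge3$, deciding whether a $\Delta$-regular graph has a $\Delta$-edge coloring is NP-complete [17], and such graphs have $\alpha\le\lceil(\Delta+1)/2\rceil$. So the theorem is false for every $C<2$, unless NP = RP.

Our sampler is also *dynamic*. It keeps the coloring exactly uniform as edges are inserted and deleted, with $O(\log^2n)$ expected amortized update time and $O(\log n)$ expected recourse (Theorem 13).

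We present the counting algorithm first, as a warmup. Its analysis yields a structural fact, which holds even when $q=\Delta$.

**Corollary 2.** *Let $q\ge\max\{\Delta,C\alpha\}$, and prescribe a color for each of $k$ distinct edges. A uniform $q$-edge coloring agrees with all $k$ prescriptions with probability at most $(256/q)^k$.*

**Related Work.** We build on the dynamic $(\Delta+O(\alpha))$-edge coloring algorithm of Bhattacharya, Costa, Panski and Solomon [4]; see also the independent work [9]. Neither paper considers sampling. Efthymiou [11] sampled vertex colorings of random graphs, approximately, by inserting edges one at a time and switching two-colored components. Orientations were used to count walks and cycles in [16, 2].

Keeping a sample uniform conditioned on some revealed information is the idea behind the randomness recycler of Fill and Huber [13], and exact dynamic sampling was studied in [12]. Liu et al. [18] recently derived an exact dynamic sampler from an inclusion–exclusion expansion, in the setting of the Lovász Local Lemma. Our treatment of negative terms is a randomized form of the involution principle of Garsia and Milne [14].

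### 1.2 Our Techniques

The algorithm of [4] peels the graph into $O(\log n)$ levels and orients each edge towards its higher endpoint, so that every node has $d=O(\alpha)$ out-edges. To color a new edge, it avoids all the colors at the head, but only the colors of the few out-edges at the tail. Any conflict that results lies at a lower level, and is repaired in the same way. We follow the same plan: *insert the edges one at a time, and push the damage downhill.*

Think of a new edge as two halves, which carry a color $a$ missing at one endpoint and a color $b$ missing at the other. To make them agree, we exchange $a$ and $b$ along the alternating path that starts at the first half. This would preserve uniformity if such paths never returned to the second half. The orientation makes returns rare. In one of its two directions, a path follows out-edges at least half of the time. So two nodes are joined by only $O(\sqrt{dq})^{\ell}$ paths of length $\ell$, while we expect each of them to be alternating with probability $O(1/q)^{\ell}$.

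Rare errors still add up over $m$ insertions, so we account for them exactly.

> When an alternating path runs into a color that we may not change, we *pin* the colors on the path and *cut* its edges. We then release the pins and glue the edges back, one at a time, by further exchanges. These may fail in the same way, and we recurse.

This expands the number of colorings of $G-e$ as a signed sum of multiples of the number of colorings of $G$.

#### 1.2.1 Handling crowded nodes and negative terms

Two obstacles remain.

(i) Pins can accumulate at a node until it has too few free colors for an exchange. When $q$ is a constant and $n$ is large, we cannot dismiss this as unlikely.

(ii) A signed sum is enough for counting, but its terms are not probabilities.

For (i), we use the asymmetry from [4] a second time. Pins on the out-edges of a node cannot crowd it, because there are at most $d$ of them, so we charge little for such pins. When a node becomes crowded, we detach it and pin the far halves of its edges instead. All but $d$ of the new pins land downhill, where they are cheap, and the total charge drops.

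For (ii), we let the current coloring travel through the tree of the expansion, away from the root along positive terms and towards the root along negative terms. The negative terms describe colorings that the exchanges fail to produce. To supply them we need finished samples, and we get these by occasionally feeding the algorithm's own output back in. A conservation argument shows that the process stops after $O(1)$ expected steps, with an exactly uniform coloring.

### 1.3 Roadmap

Section 2 sets up orientations, states and alternating chains. Section 3 constructs the expansion and uses it for counting. Section 4 turns the expansion into a sampler. The data structures are described in Appendix A.

## 2 Preliminaries

We first fix the model, and then introduce the objects on which both algorithms operate.

### 2.1 The Setting

We use a word RAM that can draw a uniform integer from a given word-sized range in constant time. We assume $q\le n^{O(1)}$; for larger $q$, read $\log(nq)$ in place of $\log n$. From now on $\alpha\ge1$ is any integer upper bound on the arboricity with $q\ge C\alpha$. We may take $\alpha=\lfloor q/C\rfloor$, so the arboricity need not be known.

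A *dynamic* graph starts with no edges and undergoes a sequence of edge insertions and deletions. This sequence does not depend on our random choices. The maximum degree stays at most $q$, and the arboricity at most $\alpha$. The *recourse* of an update is the number of edges whose color it changes.

### 2.2 Orientations

The only outside result that we use is the following. It is the dynamic peeling decomposition of [5], oriented as in [4, Section 2.3], with the parameter $\epsilon$ there set to $1/3$.

**Proposition 3** ([5, 4])**.** *In a dynamic graph of arboricity at most $\alpha$, we can deterministically maintain an orientation with all out-degrees at most $8\alpha$. The amortized time and the amortized number of reoriented edges per update are $O(\log n)$.*

We always equip $G$ with this orientation. We set $d:=8\alpha$, so that $q\ge2^{32}d$.

The procedure Walk$(v)$ picks a length $\ell\ge1$ with probability $2^{-\ell}$ and takes $\ell$ steps from $v$. In a step, it follows each out-edge of the current node with probability $1/(2d)$ and each in-edge with probability $1/(2q)$, and fails with the remaining probability.

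We regard a path $P$ as a sequence of distinct nodes, and write $\bar P$ for its reverse. Let $\omega(P)$ be the probability that Walk, started at the first node of $P$, outputs $P$.

**Lemma 4.** *Every path $P$ with $\ell\ge1$ edges has $\omega(P)+\omega(\bar P)\ge(2^{14}/q)^\ell$. Hence $G$ has at most $2n(q/2^{14})^\ell$ such paths.*

*Proof.* One of $P$ and $\bar P$ traverses $f\ge\ell/2$ edges from tail to head. Its probability is
$$2^{-\ell}(2d)^{-f}(2q)^{-(\ell-f)}\ge(4\sqrt{dq})^{-\ell}\ge(2^{14}/q)^\ell.$$
The second claim follows because $\sum_P\omega(P)\le n$. ∎

### 2.3 Ports and States

We give each node $q$ *ports*. Each edge occupies one port at each endpoint, and no port is occupied twice. The port at the tail of an edge is *light*. All other ports, occupied or not, are *heavy*. Thus every edge has one port of each kind, and every node has at most $d$ light ports.

A *labeling* $\chi$ assigns colors to the ports so that each node sees every color exactly once. It is *consistent* on an edge if the two ports of that edge have the same color. A *port coloring* is a labeling that is consistent on all edges, and $Z=Z(G)$ is the number of port colorings.

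Every port coloring induces a $q$-edge coloring, and every $q$-edge coloring is induced by exactly $\prod_v(q-\deg(v))!$ port colorings. It therefore suffices to sample and count port colorings.

**Definition 5.** A *state* $s=(D,\tau)$ consists of a set $D\subseteq E$ of *cut* edges and a set $\tau$ of *pins*. A port is *loose* if no uncut edge occupies it. A pin is a pair $(h,a)$ of a loose port and a color. No port is pinned twice, and no color is pinned twice at the same node.

We let $\Omega(s)$ be the set of labelings $\chi$ that are consistent on all uncut edges and have $\chi(h)=a$ for all pins $(h,a)$. If $s$ has $i$ pins on light ports and $j$ pins on heavy ports, then its *weight* is
$$W(s):=(2q)^{|D|}\,(4/q)^{i}\,(32/q)^{j}.$$

The *final* state $s_*=(\varnothing,\varnothing)$ has $W(s_*)=1$ and $|\Omega(s_*)|=Z$. We write $s+(h,a)$ for $s$ with the pin $(h,a)$ added, and $s-h$ for $s$ with the pin on $h$ removed.

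### 2.4 Moves and Chains

A *move* $M=(t,h,a,b)$ consists of a state $t$, an unpinned loose port $h$ at some node $v$, and two colors $a,b$ that are not pinned at $v$. Its purpose is to change the color of $h$ from $a$ to $b$. Its *reverse* is $\bar M=(t,h,b,a)$. We write
$$\Omega(M):=\Omega(t+(h,a)),\qquad W(M):=W(t+(h,a)).$$
Note that $W(\bar M)=W(M)$.

Let $\chi\in\Omega(M)$ and $a\ne b$. The uncut edges colored $a$ or $b$ form a graph of maximum degree at most two, in which $v$ has no edge of color $a$. So the component of $v$ is a path that starts at $v$ and has $\ell\ge0$ edges, colored $b,a,b,\dots$. We call it the *$M$-chain* of $\chi$.

The nodes of the chain have $2\ell+2$ ports colored $a$ or $b$. These are $h$, the $2\ell$ ports of its edges, and one more loose port at its last node. The chain is *blocked* if this last port is pinned. In that case $\ell\ge1$, since $b$ is not pinned at $v$. To *switch* the chain means to exchange $a$ and $b$ at all of its nodes. If $a=b$, then by convention the chain has no edges, is unblocked, and switching it does nothing.

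Let $P$ be a path of $\ell\ge1$ uncut edges that starts at $v$. The state $M[P]$ is obtained from $t+(h,a)$ by cutting the edges of $P$ and pinning both ports of these edges, successively, to $b,a,b,\dots$. It is defined only if no color becomes pinned twice at a node. We say that $P$ *blocks* $M$ if $M[P]$ is defined and has both $a$ and $b$ pinned at the last node of $P$.

**Lemma 6.** *For every move $M$:*

1. *$\Omega(M[P])$ is the set of $\chi\in\Omega(M)$ whose chain begins with $P$. If $M[P]$ is undefined, there is no such $\chi$.*
2. *$W(M[P])=(256/q)^{\ell}\,W(M)$, where $\ell$ is the number of edges of $P$.*
3. *The sets $\Omega(M[P])$, over the paths $P$ that block $M$, partition the set of $\chi\in\Omega(M)$ whose chain is blocked.*
4. *Switching is a bijection from the $\chi\in\Omega(M)$ with an unblocked $M$-chain to the $\chi\in\Omega(\bar M)$ with an unblocked $\bar M$-chain.*

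*Proof.* Pinning both ports of an edge to one color forces the edge to be consistent and to have that color. This gives (1). Each edge of $P$ multiplies the weight by $2q\cdot(4/q)\cdot(32/q)=256/q$, which gives (2).

A chain that begins with $P$ ends there and is blocked exactly when the next color in the alternation is pinned at the last node of $P$. This gives (3).

For (4), switching an unblocked chain keeps all uncut edges consistent, changes no port that is pinned in $t$, and gives $h$ the color $b$. The $\bar M$-chain of the result is the same path with the same last port. So switching it undoes the change, and the same holds with $M$ and $\bar M$ exchanged. ∎

## 3 A Warmup Algorithm (for Counting)

In this section we estimate the ratio $Z(G-e)/Z(G)$ for an edge $e$. Multiplying $m$ such ratios will prove part (2) of Theorem 1.

### 3.1 Algorithm Description

**The Rules.** We give every state $s\ne s_*$ a list of *children*. Each child $u$ is a state, together with a *coefficient* $c(u)>0$ and a *sign*, plus or minus. Different children may have the same state. A node is *crowded* if it has at least $q/2$ pins. We use the first of the following rules that applies.

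- **Evict** (some node is crowded). Let $v$ be the smallest crowded node, and let $r$ be its number of pins. Consider the $(q-r)!$ bijections $\pi$ from the ports of $v$ to $[q]$ that extend these pins. For each $\pi$, do the following. Cut every uncut edge $vw$, and pin its port at $w$ to the color that $\pi$ gives its port at $v$. Then remove all pins at $v$. If no color is pinned twice at a node, the result $s_\pi$ is a plus child with coefficient $1/q!$.

- **Release** (there are $p\ge1$ pins). For each pin $(h,a)$, let $B_h$ be the set of colors that are not pinned at the node of $h$ in $s-h$. The state $s-h$ is a *main child* with coefficient $1/(p|B_h|)$. We *attach* to it the moves $M=(s-h,h,a,b)$ for $b\in B_h$, each with *rate* $\rho(M)=1/(p|B_h|)$.

- **Glue** ($s=(D,\varnothing)$ with $D\ne\varnothing$). Let $f$ be the smallest edge in $D$, with heavy port $h$ and light port $h'$. The state $(D\setminus\{f\},\varnothing)$ is the only main child, and it has coefficient $q$. We attach to it the moves $M=(s+(h',b),h,a,b)$ for $a,b\in[q]$, each with rate $\rho(M)=1$.

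All main children are plus children. Under Release and Glue, each move $M$ also contributes *side children*, all with coefficient $\rho(M)$:

- a plus child $M[P]$ for every path $P$ that blocks $M$;
- a minus child $\bar M[P]$ for every path $P$ that blocks $\bar M$.

The *share* of a child $u$ of $s$ is $\sigma(u):=c(u)W(u)/W(s)$.

**The Expansion Tree.** Fix an edge $e$ of $G$. We start from the state $(\{e\},\varnothing)$, whose labelings are the port colorings of $G-e$, and apply the rules repeatedly. This gives a rooted tree, possibly infinite, whose vertices we call *terms*. We write $\Omega(x)$ and $W(x)$ for the labelings and the weight of the state of a term $x$.

Let $\kappa(x)$ be the product of the coefficients on the way from the root to $x$, and let $\operatorname{sgn}(x)=\pm1$ be the product of the signs. We call $x$ *positive* or *negative* accordingly. We reserve the word *leaf* for terms whose state is $s_*$. The main child of the root is the *main leaf* $x_*$. It is positive and has $\kappa(x_*)=q$.

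**Drawing a Random Leaf.** We never build this tree, but only walk down it at random. The procedure Propose$(s)$ guesses a side child of $s$. It picks a uniform sign, and it picks a move and a path $P$ as follows.

- Under Release, pick a pin $(g,a')$ and a color $b'$ uniformly. Run Walk from the node of $g$, reverse the result with probability $1/2$, and call it $P$. If exactly one of $a',b'$ is pinned at the first node of $P$, let $(h,a)$ be that pin and let $b$ be the other color.
- Under Glue, pick $a$ and $b$ uniformly. With probability $1/2$, let $P$ be the output of Walk from the node of $h$. Otherwise, let $P$ be the reversed output of Walk from the node of $h'$.

If a side child with this sign, move and path exists, Propose outputs it. Otherwise it fails. Let $\phi(u)$ be the probability that it outputs $u$.

> **Algorithm 1: DrawChild$(s)$**
> 1. Under Evict, pick $\pi$ uniformly. If $s_\pi$ is a child, return it with probability $(q-r)!\,\sigma(s_\pi)$.
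> 2. Under Release or Glue, toss a fair coin.
>    - Heads: pick one of the $k$ main children $u$ uniformly, and return it with probability $2k\sigma(u)$.
>    - Tails: run Propose$(s)$. If it outputs $u$, return $u$ with probability $2\sigma(u)/\phi(u)$.
> 3. If nothing was returned, fail.

> **Algorithm 2: DrawLeaf$(e)$**
> 1. Start at the root, and repeatedly go to the child returned by DrawChild. In the first call, force the coin to be tails.
> 2. If a call fails, return $\bot$. If a leaf is reached, return it.

> **Algorithm 3: Count$(G,\epsilon)$**
> 1. Insert the edges $e_1,\dots,e_m$ into the empty graph, one at a time.
> 2. After inserting $e_i$, run DrawLeaf$(e_i)$ independently $K=\lceil100m/\epsilon^2\rceil$ times. A run scores $q(1+\operatorname{sgn}(x))$ if it returns a leaf $x$, and $q$ if it returns $\bot$. Let $Y_i$ be the average score.
> 3. Return $\prod_v\frac{q!}{(q-\deg(v))!}\big/\prod_iY_i$, or $0$ if some $Y_i$ is $0$.

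The rest of this section establishes the following guarantee.

**Theorem 7.** *For $0<\epsilon\le1$, the warmup algorithm returns the number of $q$-edge colorings of $G$ within a factor $1\pm\epsilon$, with probability at least $3/4$. Its expected running time is $\tilde O(n+m^2/\epsilon^2)$.*

### 3.2 Analysis of the Warmup Algorithm

We show that each rule is an exact identity, and then that the expansion converges. The moves of Release and Glue have the following two properties.

**(P1)** Every move has $\Omega(M)\subseteq\Omega(s)$. For each $\chi\in\Omega(s)$, the rates of the moves with $\chi\in\Omega(M)$ sum to $1$.

**(P2)** Every move attached to a main child $u$ has $\Omega(\bar M)\subseteq\Omega(u)$. For each $\chi\in\Omega(u)$, the rates of the moves attached to $u$ with $\chi\in\Omega(\bar M)$ sum to $c(u)$.

Indeed, under Release every move has $\Omega(M)=\Omega(s)$, and the only move counted in (P2) is the one with $b=\chi(h)$. Under Glue, the only move counted in (P1) has $(a,b)=(\chi(h),\chi(h'))$, and the $q$ moves counted in (P2) are those with $b=\chi(h)$.

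**Lemma 8.** *Every state $s\ne s_*$ satisfies*
$$|\Omega(s)|=\sum_{u\text{ plus}}c(u)|\Omega(u)|-\sum_{u\text{ minus}}c(u)|\Omega(u)|.$$

*Proof.* Consider Evict. If $\chi\in\Omega(s)$ equals $\pi$ at $v$, then $\chi$ satisfies all the pins of $s_\pi$, so $s_\pi$ is a child. In $s_\pi$, every port of $v$ is loose and unpinned. Hence overwriting the colors at $v$ with $\pi$ is a $q!$-to-one map from $\Omega(s_\pi)$ onto the set of $\chi\in\Omega(s)$ that equal $\pi$ at $v$. Summing over $\pi$ proves the claim.

For the other rules, (P1) and (P2) give
$$|\Omega(s)|=\sum_M\rho(M)|\Omega(M)|,\qquad\sum_{u\text{ main}}c(u)|\Omega(u)|=\sum_M\rho(M)|\Omega(\bar M)|.$$
By parts (3) and (4) of Lemma 6,
$$|\Omega(M)|=|\Omega(\bar M)|+\sum_{P\text{ blocks }M}|\Omega(M[P])|-\sum_{P\text{ blocks }\bar M}|\Omega(\bar M[P])|.$$
Multiply by $\rho(M)$ and sum over $M$. ∎

**Lemma 9.** *Let $s\ne s_*$.*

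1. *Under Evict, every child has $(q-r)!\,\sigma(u)\le1/q$.*
2. *Under Release or Glue, each of the $k$ main children has $\sigma(u)\le1/(2k)$.*
3. *Every side child has $\sigma(u)\le\phi(u)/4$.*

*Consequently, the shares of the children of $s$ sum to at most $3/4$, and DrawChild returns each child $u$ with probability exactly $\sigma(u)$.*

*Proof.* For (1), we write $W(s_\pi)/W(s)$ as a product over the ports of $v$. A pinned heavy port contributes $q/32$. A heavy port of an uncut edge contributes $2q\cdot4/q=8$, because the new pin at the other end is on a light port. In both cases a light port contributes $8$ times as much, and $v$ has at most $d$ light ports. All remaining ports contribute $1$. Hence
$$W(s_\pi)/W(s)\le8^{d}\,8^{q-r}\,(q/32)^r.$$
The geometric mean of the $r$ largest factors of $q!$ is at least $(q!)^{1/q}\ge q/\mathrm e$, so $q!/(q-r)!\ge(q/\mathrm e)^r$. Using $r\ge q/2$, $\mathrm e/4<2^{-1/2}$ and $q\ge2^{32}d$, we get
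$$(q-r)!\,\sigma(s_\pi)\le\mathrm e^r\,8^{d+r}\,32^{-r}=8^d(\mathrm e/4)^r\le2^{3d-q/4}\le1/q.$$

For (2), under Release no node is crowded, so $|B_h|\ge q/2$. Removing a pin multiplies the weight by at most $q/4$. Hence $\sigma(s-h)\le\frac2{pq}\cdot\frac q4=\frac1{2p}$. Under Glue, the main child has share $q\cdot\frac1{2q}=\frac12$.

For (3), let $u$ be a side child whose path $P$ has $\ell$ edges. Suppose first that the rule is Release. Then $W(M)=W(s)$, so Lemma 6(2) gives
$$\sigma(u)\le\frac2{pq}\left(\frac{256}q\right)^\ell.$$
At each end of $P$, exactly one of $a,b$ is pinned in $s$. Propose outputs $u$ precisely when it picks one of these two pins, the other color and the sign of $u$, walks along $P$ from that end, and makes the right decision about reversing. By Lemma 4,
$$\phi(u)=\frac{\omega(P)+\omega(\bar P)}{4pq}\ge\frac{64^\ell}{8}\,\sigma(u)\ge4\sigma(u).$$

Now suppose that the rule is Glue. The path $P$ joins the endpoints of the cut edge $f$ without using $f$, so $\ell\ge2$. We have $W(M)=(128/q^2)W(s)$, and hence $\sigma(u)=(128/q^2)(256/q)^\ell$. By Lemma 4,
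$$\phi(u)=\frac{\omega(P)+\omega(\bar P)}{4q^2}\ge\frac{64^\ell}{512}\,\sigma(u)\ge4\sigma(u).$$

Since $\sum_u\phi(u)\le1$, the shares sum to at most $1/q$ under Evict and to at most $1/2+1/4$ otherwise. The three bounds also show that every acceptance probability in DrawChild is at most $1$. Multiplying it by the probability of picking $u$ gives $\sigma(u)$. ∎

The weights now turn out to bound the true number of labelings in every state.

**Lemma 10.** *We have $Z>0$, and $|\Omega(s)|\le Z\cdot W(s)$ for every state $s$.*

*Proof.* Let $\Lambda$ be the maximum of $|\Omega(s)|/W(s)$ over the finitely many states. It is positive, since the state $(E,\varnothing)$ admits every labeling. For $s\ne s_*$, Lemmas 8 and 9 give
$$|\Omega(s)|\le\sum_uc(u)\,\Lambda W(u)\le\tfrac34\Lambda W(s).$$
So the maximum is attained at $s_*$, and $\Lambda=Z$. ∎

**Lemma 11.** *The expansion tree of any edge $e$ has the following properties.*

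1. *$\sum_x\kappa(x)W(x)\le8q$, where the sum is over all terms.*
2. *DrawLeaf returns each leaf $x\ne x_*$ with probability $\kappa(x)/q$, and never returns $x_*$. These probabilities sum to at most $1/2$.*
3. *The number $\gamma:=\sum_{x\text{ leaf}}\operatorname{sgn}(x)\kappa(x)$ is at least $q/2$, and $Z(G-e)=\gamma Z(G)$.*

*Proof.* The root has weight $2q$. So the product of the shares on the way to a term $x$ is $\kappa(x)W(x)/(2q)$. By Lemma 9, these products sum to at most $(3/4)^j$ over the terms at depth $j$. Summing over $j$ gives (1).

Forcing the first coin excludes $x_*$ and doubles the probability of each side child of the root. So a leaf $x\ne x_*$ is reached with probability $2\kappa(x)/(2q)$. The first call succeeds with probability at most $2\cdot\frac14$. This gives (2), and also $\gamma\ge q-q/2$.

Finally, apply Lemma 8 to all non-leaf terms of depth less than $j$. This writes $Z(G-e)$ as the sum of $\operatorname{sgn}(x)\kappa(x)|\Omega(x)|$ over the leaves of depth less than $j$ and the terms of depth $j$. By Lemma 10, the latter contribute at most $2qZ(3/4)^j$ in absolute value. Letting $j\to\infty$ gives (3). ∎

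The next lemma is proved in Appendix A.2.

**Lemma 12.** *DrawLeaf runs in $O(\log n)$ expected time.*

*Proof of Theorem 7.* Let $\gamma_i$ be the value of $\gamma$ when $e_i$ is inserted. The empty graph has $(q!)^n$ port colorings. By Lemma 11(3), the number of $q$-edge colorings of $G$ is therefore
$$\prod_v\frac{q!}{(q-\deg(v))!}\Big/\prod_i\gamma_i.$$
By Lemma 11(2), each score for $e_i$ has mean $\gamma_i$ and variance at most $q^2/2\le2\gamma_i^2$. The $Y_i$ are independent, so $\prod_i(Y_i/\gamma_i)$ has mean $1$ and variance at most $(1+2/K)^m-1\le\epsilon^2/25$. By Chebyshev's inequality, it lies within $\epsilon/2$ of $1$ with probability at least $21/25$. In that case the output has the required accuracy.

The time bound follows from Lemma 12 and Proposition 3. ∎

We can also deduce Corollary 2. If two adjacent edges are prescribed the same color, the probability is zero. Otherwise, cut the $k$ edges and pin both ports of each to its prescribed color. The labelings of this state are exactly the port colorings that agree with the prescriptions. Its weight is $(256/q)^k$, and Lemma 10 applies.

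## 4 The Sampling Algorithm

We now use the expansion tree of an edge $e$ to turn a uniform port coloring of $G-e$ into a uniform port coloring of $G$, and back. Throughout an update, $G$ denotes the graph that contains $e$, and its orientation is fixed.

### 4.1 Algorithm Description

**Informal Description.** During an update, the algorithm is at a *position* $(x,\chi)$, where $x$ is a term and $\chi\in\Omega(x)$. Moving the minus children to the left in Lemma 8 gives an equality between two sums of nonnegative terms. We realize it by two random maps, Forward and Backward, which carry each side onto the other.

An insertion starts at the root and follows these maps until it reaches a positive leaf, where $\chi$ is a port coloring of $G$. For the maps to balance, the negative leaves must also be supplied with port colorings of $G$. We supply them by diverting some of the arrivals at the main leaf. A deletion runs the same process in the opposite direction.

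**Formal Description.** Fix a state $s\ne s_*$. Its *left side* consists of $s$ and its minus children, and its *right side* consists of its plus children. In the following two maps, $\chi$ changes only where we say so.

> **Algorithm 4: Forward** (from the left side of $s$ to its right side)
> 1. Under Evict, let $\pi$ be the restriction of $\chi$ to $v$. Permute the colors at $v$ uniformly at random, and go to $s_\pi$.
> 2. Under Release or Glue:
>    - From $s$: pick a move $M$ with $\chi\in\Omega(M)$, with probability $\rho(M)$. If the $M$-chain $P$ is blocked, go to the plus child $M[P]$. Otherwise, switch it and go to the main child to which $M$ is attached.
>    - From a minus child $\bar M[P]$: go to the main child to which $M$ is attached.

> **Algorithm 5: Backward** (from the right side of $s$ to its left side)
> 1. Under Evict, from $s_\pi$: overwrite the colors at $v$ with $\pi$, and go to $s$.
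> 2. Under Release or Glue:
>    - From a main child $u$: pick a move $M$ attached to $u$ with $\chi\in\Omega(\bar M)$, with probability $\rho(M)/c(u)$. If the $\bar M$-chain $P$ is blocked, go to the minus child $\bar M[P]$. Otherwise, switch it and go to $s$.
>    - From a plus side child $M[P]$: go to $s$.

During an insertion, we call the positive terms *descending* and the negative terms *ascending*. During a deletion, we use the opposite convention. In both cases, a plus child has the same direction as its parent, and a minus child has the other direction.

An *exit* is a descending leaf or an ascending root. An *entrance* is an ascending leaf or a descending root.

> **Algorithm 6: Step** (from a position $(x,\chi)$, where $x$ is not an exit)
> 1. Let $y:=x$ if $x$ is descending, and let $y$ be the parent of $x$ otherwise.
> 2. Apply the map of $y$ to $(x,\chi)$. This is Forward if $y$ is descending, and Backward otherwise.

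We start with a uniform labeling of the empty graph. A new edge occupies the smallest unoccupied port at each endpoint.

> **Algorithm 7: Insert$(e)$**
> 1. Add $e$ to the graph, update the orientation, and start at the root.
> 2. Call Step until an exit is reached. This exit is a positive leaf.
> 3. If it is $x_*$, run DrawLeaf$(e)$. If that returns a negative leaf, *jump* to it with the same $\chi$ and go to line 2.
> 4. Stop.

> **Algorithm 8: Delete$(e)$**
> 1. Repeat the following until a starting leaf is chosen. Run DrawLeaf$(e)$ and toss a fair coin. On heads, choose the returned leaf if there is one and it is positive. On tails, choose $x_*$ unless a negative leaf was returned.
> 2. Call Step until an exit is reached. This exit is a negative leaf or the root.
> 3. If it is a negative leaf, *jump* to $x_*$ with the same $\chi$ and go to line 2.
> 4. Stop, remove $e$ from the graph, and update the orientation.

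These procedures have the following guarantee.

**Theorem 13.** *Let $q\ge C\alpha$, and let $G$ be a dynamic graph whose maximum degree is always at most $q$ and whose arboricity is always at most $\alpha$. After each update, the sampling algorithm holds an exactly uniform $q$-edge coloring of $G$. It has $O(\log n)$ expected recourse per update and, after $O(n)$ preprocessing time, $O(\log^2n)$ expected amortized update time.*

Part (1) of Theorem 1 follows by inserting the edges one at a time. We prove uniformity and the recourse bound in Section 4.2, and the time bound in Appendix A.3.

### 4.2 Analysis of the Sampling Algorithm

Fix an update, and give each position the *mass* $\nu(x,\chi):=\kappa(x)$. By Lemmas 10 and 11(1), the total mass is at most $8qZ$. A random map sends the mass of a position to its possible outcomes, in proportion to their probabilities.

**Lemma 14.** *For every non-leaf term $y$, Forward sends the restriction of $\nu$ to the left side of $y$ to the restriction of $\nu$ to its right side. Backward does the reverse.*

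*Proof.* Let $s$ be the state of $y$. After dividing by $\kappa(y)$, each labeling of $s$ has mass $1$, and each labeling of a child $u$ has mass $c(u)$.

Under Evict, we use the $q!$-to-one map from the proof of Lemma 8. Forward spreads the unit mass of a labeling evenly over its $q!$ preimages, and Backward collects it again.

Now consider Forward under Release or Glue. By (P1), the mass at $s$ splits into a mass of $\rho(M)$ for every move $M$ and every $\chi\in\Omega(M)$. By Lemma 6(3), the blocked labelings give exactly $\rho(M)$ to each labeling of each plus child $M[P]$.

At the main child to which $M$ is attached, each unblocked labeling in $\Omega(\bar M)$ receives $\rho(M)$ through a switch, by Lemma 6(4). Each blocked labeling in $\Omega(\bar M)$ receives $\rho(M)$ from a minus child, by Lemma 6(3) applied to $\bar M$. By (P2), each labeling of a main child $u$ thus receives $c(u)$ in total.

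The proof for Backward is the same, with the roles of $M$ and $\bar M$ exchanged, and those of (P1) and (P2). ∎

**Lemma 15.** *Step sends the restriction of $\nu$ to the non-exits to the restriction of $\nu$ to the non-entrances.*

*Proof.* Let $y$ be a non-leaf term. The map of $y$ takes its inputs from the ascending children of $y$, and from $y$ itself if $y$ is descending. It sends its outputs to the descending children of $y$, and to $y$ itself if $y$ is ascending.

So every non-exit is an input of exactly one map, namely the one that Step applies to it. Every non-entrance is an output of exactly one map, and no entrance is an output of any. Summing Lemma 14 over $y$ proves the claim. ∎

**Lemma 16.** *Suppose that $\chi$ is a uniform port coloring before the update. Then:*

1. *the expected number of visits to any position $(x,\chi')$ is at most $2\kappa(x)/(qZ)$, and*
2. *the update stops with probability $1$, with a uniform port coloring of the updated graph.*

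*Proof.* Let $\kappa^-\le q/2$ be the sum of $\kappa(x)$ over the negative leaves. We define two measures on positions.

- $\nu_{\rm root}$ gives mass $1$ to each position at the root.
- $\nu_{\rm leaf}$ gives mass $q-\kappa^-$ to each position at $x_*$, and mass $\kappa(x)$ to each position at any other positive leaf $x$.

By Lemma 11(3), both have total mass $\gamma Z$. Let $(\nu_{\rm in},\nu_{\rm out})$ be $(\nu_{\rm root},\nu_{\rm leaf})$ for an insertion, and $(\nu_{\rm leaf},\nu_{\rm root})$ for a deletion.

The starting position has distribution $\nu_{\rm in}/(\gamma Z)$. This is immediate for an insertion. For a deletion, Lemma 11(2) shows that a round of line 1 chooses a positive leaf $x\ne x_*$ with probability $\kappa(x)/(2q)$, and chooses $x_*$ with probability $(q-\kappa^-)/(2q)$. This choice is independent of $\chi$.

The successive positions form a Markov chain whose transitions are the calls to Step and the jumps. Let $Q$ be its transition matrix, in which a row sums to less than $1$ where the algorithm may stop. We claim that
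$$\nu=\nu_{\rm in}+\nu Q.\tag{$*$}$$
All starts and all jumps land on entrances, so Lemma 15 gives $(*)$ at the non-entrances. We check the entrances separately.

- In an insertion, the root gets its mass from $\nu_{\rm in}$. A position at a negative leaf $x$ receives $q\cdot\kappa(x)/q=\kappa(x)$ by a jump from $x_*$.
- In a deletion, the positive leaves other than $x_*$ get their mass from $\nu_{\rm in}$. A position at $x_*$ gets $q-\kappa^-$ from $\nu_{\rm in}$, and $\kappa^-$ by jumps from the negative leaves.

This proves $(*)$. In both cases, multiplying $\nu$ at each position by the probability of stopping there gives $\nu_{\rm out}$.

By $(*)$ and induction, $\sum_{j=0}^{J}\nu_{\rm in}Q^j\le\nu$ pointwise for every $J$. Hence the expected number of visits to a position is at most its mass divided by $\gamma Z$. Since $\gamma\ge q/2$, this gives (1). Summing over all positions, the expected total number of visits is at most $8qZ\cdot2/(qZ)=16$. In particular, the update stops with probability $1$.

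The probability of stopping at a position is the expected number of visits to it, times the probability of stopping on a visit. So the distribution of the last position is pointwise at most $\nu_{\rm out}/(\gamma Z)$. Both are probability distributions, so they are equal. Under $\nu_{\rm leaf}$ the labeling is uniform over the port colorings of $G$, and under $\nu_{\rm root}$ it is uniform over those of $G-e$. ∎

By induction on the updates, the coloring is always uniform. It remains to bound the work.

The *size* of a call to Step is $q$ if it uses Evict. Otherwise the size is $1+\ell$, where $\ell$ is the number of edges of the chain that the call examines, or of the path of the side child from which it starts. A call changes the colors of at most twice as many ports as its size. So the next lemma implies the recourse bound in Theorem 13.

**Lemma 17.** *The expected total size of the calls to Step during an update is $O(\log n)$.*

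*Proof.* For a move $M$ and a labeling $\chi\in\Omega(M)$, let $\ell_M(\chi)$ be the number of edges of the $M$-chain. By Lemmas 4, 6 and 10, for $j\ge1$ the number of $\chi\in\Omega(M)$ with $\ell_M(\chi)\ge j$ is at most
$$2n\,(q/2^{14})^j\,(256/q)^j\,ZW(M)=2n\cdot64^{-j}\,ZW(M).$$
It is also at most $ZW(M)$. Summing the smaller bound over $j$ gives
$$T(M):=\sum_{\chi\in\Omega(M)}(1+\ell_M(\chi))=O(\log n)\cdot ZW(M).$$

Fix a non-leaf term $y$ with state $s$. Let $S(y)$ be the sum, over the input positions of the map of $y$, of the mass of the position times the expected size of the call made there.

Under Evict, Lemmas 8, 9(1) and 10 give $|\Omega(s)|\le ZW(s)/q$. Both sides of $y$ have total mass $\kappa(y)|\Omega(s)|$, so $S(y)\le\kappa(y)ZW(s)$.

Under the other rules, each call is associated with a move $M$. It handles either a labeling in $\Omega(M)$ and its $M$-chain, or a labeling in $\Omega(\bar M)$ and its $\bar M$-chain. As in the proof of Lemma 14, each such combination carries mass at most $\kappa(y)\rho(M)$. Hence
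$$S(y)\le\kappa(y)\sum_M\rho(M)\bigl(T(M)+T(\bar M)\bigr)=O(\log n)\cdot\kappa(y)Z\sum_M\rho(M)W(M).$$
The last sum equals $W(s)$ under Release and $128W(s)$ under Glue.

By Lemmas 16(1) and 11(1), the expected total size is at most
$$\frac2{qZ}\sum_yS(y)=\frac{O(\log n)}q\sum_y\kappa(y)W(y)=O(\log n).\qquad∎$$

## References

1. D. Abdolazimi, K. Liu, S. Oveis Gharan. A matrix trickle-down theorem on simplicial complexes and applications to sampling colorings. FOCS 2021.
2. D. Achlioptas, F. Iliopoulos. Focused stochastic local search and the Lovász Local Lemma. SODA 2016.
3. K. Bhandari, M. Huber. Proper colorings of a graph in linear time using a number of colors linear in the maximum degree of the graph. arXiv:2512.24522.
4. S. Bhattacharya, M. Costa, N. Panski, S. Solomon. Arboricity-dependent algorithms for edge coloring. SWAT 2024.
5. S. Bhattacharya, M. Henzinger, D. Nanongkai, C. Tsourakakis. Space- and time-efficient algorithm for maintaining dense subgraphs on one-pass dynamic streams. STOC 2015.
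6. J.-Y. Cai, H. Guo, T. Williams. The complexity of counting edge colorings and a dichotomy for some higher domain Holant problems. FOCS 2014.
7. C. Carlson, X. Chen, W. Feng, E. Vigoda. Optimal mixing for randomly sampling edge colorings on trees down to the max degree. SODA 2025.
8. Z. Chen, Y. Wang, C. Zhang, Z. Zhang. Decay of correlation for edge colorings when $q>3\Delta$. ICALP 2025.
9. A. B. G. Christiansen, E. Rotenberg, J. Vlieghe. Sparsity-parameterised dynamic edge colouring. SWAT 2024.
10. M. Delcourt, M. Heinrich, G. Perarnau. The Glauber dynamics for edge-colorings of trees. *Random Structures & Algorithms* 57, 2020.
11. C. Efthymiou. A simple algorithm for sampling colorings of $G(n,d/n)$ up to the Gibbs uniqueness threshold. *SIAM J. Comput.* 45, 2016.
12. W. Feng, N. K. Vishnoi, Y. Yin. Dynamic sampling from graphical models. STOC 2019.
13. J. A. Fill, M. Huber. The randomness recycler: a new technique for perfect sampling. FOCS 2000.
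14. A. M. Garsia, S. C. Milne. A Rogers–Ramanujan bijection. *J. Combin. Theory Ser. A* 31, 1981.
15. A. Haqi. Sampling line-graph colorings with constant extra colors. arXiv:2609.27440.
16. T. P. Hayes. A simple condition implying rapid mixing of single-site dynamics on spin systems. FOCS 2006.
17. D. Leven, Z. Galil. NP completeness of finding the chromatic index of regular graphs. *J. Algorithms* 4, 1983.
18. H. Liu, C. Wang, Y. Yin, Y. Zhang, C. Zhou. A counting and sampling Lovász Local Lemma. arXiv:2608.08616.
19. B. D. McKay, N. C. Wormald. Uniform generation of random Latin rectangles. *J. Combin. Math. Combin. Comput.* 9, 1991.
20. V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. *Diskret. Analiz* 3, 1964.
21. V. G. Vizing. Critical graphs with a given chromatic class. *Diskret. Analiz* 5, 1965.
22. Y. Wang, C. Zhang, Z. Zhang. Sampling proper colorings on line graphs using $(1+o(1))\Delta$ colors. STOC 2024.

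## A Data Structures

We store every set in a balanced search tree with subtree sizes. In $O(\log n)$ time, we can then insert, delete or look up an element, select the $i$-th element, or select the $i$-th missing element of a subset of $[q]$.

### A.1 Representing a Position

**The Graph.** Each node stores its occupied ports, its in-edges and its out-edges. A step of Walk, the choice of a port for a new edge, and the reorientation of an edge each take $O(\log n)$ time.

**The Labeling.** Writing down the initial labeling would take $nq$ time, so we expose it lazily. Each node stores its exposed (port, color) pairs, indexed both by port and by color. When we need the color of an unexposed port, we draw a uniform unexposed color. When we need the port of an unexposed color, we draw a uniform unexposed port.

We expose every pair before changing it. Given everything seen so far, the unexposed parts at the nodes therefore remain independent uniform bijections, and the simulation is exact. We expose both ports of an edge when it is inserted, so the edge coloring is stored explicitly.

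**The Term.** We store the cut edges and the pins of the current state, the pins at each node indexed by color, and the set of crowded nodes. A stack records the way from the root to the current term. Each entry names a child and lists the changes that it made to the state. Passing between a term and one of its children, in either direction, takes $O(\log n)$ time per change. The cost of discarding a stack is charged to building it.

### A.2 Proof of Lemma 12

Consider a call to DrawChild at a state with $p$ pins, and let $\ell$ be the length that Walk would draw in this call. Under Evict we have $q\le2p$. By the formulas in the proof of Lemma 9, every acceptance probability is therefore an explicit ratio of integers with $O(p+\ell)$ words. We can compute this ratio, and toss a coin with exactly this bias, in expected time polynomial in $p+\ell$. The whole call thus takes $(1+p+\ell)^{O(1)}\log n$ expected time.

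Under Release or Glue, the number of pins grows by at most $2\ell+2$. Under Evict it does not grow, since $r$ pins are removed and at most $q-r\le r$ are added.

Draw the lengths $\ell_1,\ell_2,\dots$ of the successive calls in advance. They are independent geometric variables. If the $i$-th call takes place, then its expected time, given these lengths and the earlier calls, is at most $R_i\log n$, where
$$R_i=(i+\ell_1+\dots+\ell_i)^{O(1)}.$$
We have $\mathbb E[R_i^2]\le(2i)^{O(1)}$. The first call succeeds with probability at most $1/2$ and each later call with probability at most $3/4$, so the $i$-th call takes place with probability at most $(3/4)^{i-1}$. By the Cauchy–Schwarz inequality, the expected total time is at most
$$\sum_{i\ge1}(3/4)^{(i-1)/2}\,(2i)^{O(1)}\log n=O(\log n).\qquad∎$$

### A.3 Implementing the Sampling Algorithm

**Lemma 18.** *The sampling algorithm has $O(\log^2n)$ expected amortized update time.*

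*Proof.* To choose its move, a call to Step reads at most two ports, picks at most one uniform pin, and picks at most one uniform color from $B_h$ or $[q]$. This takes $O(\log n)$ time. Tracing and switching a chain, recoloring an evicted node, and updating the current term all take $O(\log n)$ time per unit of size. By Lemma 17, the calls to Step take $O(\log^2n)$ expected time per update.

An insertion calls DrawLeaf once per visit to $x_*$, which is at most twice in expectation by Lemma 16(1). A deletion calls it once per round of line 1, and each round succeeds with probability $\gamma/(2q)\ge1/4$. Every call uses fresh randomness, so by Lemma 12 these calls take $O(\log n)$ expected time in total.

Finally, by Proposition 3, maintaining the orientation and the sets of in-edges and out-edges takes $O(\log^2n)$ amortized time. ∎

Creating the empty search trees takes $O(n)$ time. This completes the proof of Theorem 13.
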